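\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{question}{Open problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Controllability for all non-quadratic fluxes]{Small-time local controllability of generalized KdV systems for all lengths and all non-quadratic fluxes}
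\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 93B05, 93C20}
\keywords{KdV, Gardner equation, small-time local controllability, critical lengths, wave packets}

\begin{document}

\begin{abstract}
We study the equation $\p_ty+\p_x^3y+\p_xy+\p_xf(y)=0$ on an interval, with one Neumann boundary control. Rosier showed that its linearization is not controllable when the length is critical. For the KdV flux $f(y)=y^2/2$, the works of Coron--Koenig--Nguyen, Niu--Xiang and Zhuo--Liu show that the nonlinear system is not small-time locally controllable at any critical length.

We prove that quadratic fluxes are the only exception. For every other smooth flux of at most cubic growth, and for every length, the system is small-time locally exactly controllable with states and controls small in $L^2$. This includes the modified KdV equation, and the Gardner equation with an arbitrarily small nonzero cubic coefficient. For data in $H^1_0$, and a flux that is not quadratic near $0$, no growth condition is needed and the state can be kept uniformly small. Together with the known negative results, this classifies all fluxes and all lengths.
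\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the generalized Korteweg--de Vries (KdV) control system
\begin{equation}\label{sys}
\left\{
\begin{array}{ll}
\p_ty+\p_x^3y+\p_xy+\p_xf(y)=0 & \text{in }(0,T)\times(0,L),\\
y(t,0)=y(t,L)=0,\quad \p_xy(t,L)=u(t) & \text{in }(0,T),\\
y(0,\cdot)=y_0 & \text{in }(0,L).
\end{array}\right.
\end{equation}
The state $y$ and the control $u$ are real. The flux always satisfies
\[
f\in C^\infty(\R),\qquad f(0)=f'(0)=0 .
\]
The KdV equation is the case $f=y^2/2$, and the modified KdV equation is the case $f=\pm y^3/3$. The Gardner equation, $f=y^2/2+cy^3$, is a standard model for internal waves \cite{HM06}. We call $f$ \emph{quadratic} if $f(y)=cy^2$ for some $c\in\R$.

Solutions are taken in the energy space
\[
\E=C([0,T];L^2(0,L))\cap L^2(0,T;H^1_0(0,L)).
\]
When the data are only in $L^2$, we impose the growth condition
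\begin{equation}\label{growth}
|f''(y)|\le C(1+|y|),\qquad y\in\R,
\end{equation}
which all three examples satisfy. See \cite{RZ06} for generalized KdV equations on an interval.

\begin{definition}\label{def:stlc}
System \eqref{sys} is \emph{small-time locally controllable} if for all $T,\eps>0$ there is $\delta>0$ with the following property. Whenever $\|y_0\|_{L^2}+\|y_T\|_{L^2}\le\delta$, there are a control with $\|u\|_{L^2(0,T)}\le\eps$ and a solution $y\in\E$ of \eqref{sys} with $y(T)=y_T$.
\end{definition}

\subsection{An open problem}

Rosier \cite{Ros97} proved that the linear system ($f=0$) is controllable exactly when $L$ lies outside the set of \emph{critical lengths}
\[
\mathcal N=\Big\{2\pi\sqrt{(k^2+kl+l^2)/3}\;:\;k,l\in\N^*\Big\}.
\]
At a critical length, a nonzero finite-dimensional space $M$ of directions is lost. Whether the nonlinearity recovers these directions in small time was a central question of the subject; see \cite[Open problem 8.8]{Cor07a} and \cite[Open problem 10]{Cor07b}.

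For the KdV flux, Coron and Cr\'epeau \cite{CC04} introduced the power series method and stated a positive result when $\dim M=1$. Large-time controllability was studied by Cerpa \cite{Cer07} and by Cerpa and Cr\'epeau \cite{CC09}. Coron, Koenig and Nguyen \cite{CKN24} then found that the quadratic term creates a drift, which obstructs small-time controllability when $2k+l\notin3\N^*$. Niu and Xiang \cite{NX25} obtained an obstruction when $2k+l\in3\N^*$ and $k\ne l$. These two results require controls that are small in $H^1$ and $H^{4/3}$ respectively, and both papers ask what happens in $L^2$.

Very recently, Zhuo and Liu \cite{ZL26} used the Lax pair to prove that the KdV system fails Definition~\ref{def:stlc} at every critical length. For $L\in2\pi\N^*$ they found a spectral invariant that prevents local controllability in any time, and they showed that the cubic coefficient used in \cite{CC04} vanishes. In view of their work, we know of no flux and no critical length for which small-time local controllability had been established.

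One may therefore ask whether the negative answer is due to the critical lengths or to the KdV equation itself.

\begin{question}
For which pairs $(f,L)$ is system \eqref{sys} small-time locally controllable?
\end{question}

The quadratic drift depends only on $f''(0)$. This suggests that the obstruction should persist when terms of higher order are added to the KdV flux. We show that it never does.

\subsection{Statement of the results}

\begin{maintheorem}
Let $f$ satisfy \eqref{growth} and not be quadratic. Then system \eqref{sys} is small-time locally controllable for every $L>0$.
\end{maintheorem}

If $f=cy^2$ with $c\neq0$, then $2cy$ solves the KdV system. By \cite[Corollary 1.3(i)]{ZL26}, that system is small-time locally controllable if and only if $L\notin\mathcal N$. The same holds for $c=0$ by \cite{Ros97}. Hence, under \eqref{growth},
\begin{center}
\emph{system \eqref{sys} fails to be small-time locally controllable\\ if and only if $L\in\mathcal N$ and $f$ is quadratic.}
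\end{center}
The preprint \cite{ZL26} is needed for the negative half of this statement. Our proofs do not use it.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Flux & $L\notin\mathcal N$ & $L\in\mathcal N$\\ \hline
$f=0$ & Positive \cite{Ros97} & Negative \cite{Ros97}\\ \hline
$f=cy^2$, $c\ne0$ & Positive \cite{Ros97} & Negative \cite{ZL26}, after \cite{CKN24,NX25}\\ \hline
Every other flux & Positive (linear test) & Positive, \textbf{Main Theorem}\\ \hline
\end{tabular}
\medskip
\caption{Small-time local controllability in $L^2$.}
\end{table}

The mechanism needs neither large amplitudes nor the growth condition.

\begin{theorem}\label{thm:germ}
Let $f$ be any smooth flux that does not coincide with a quadratic flux on any neighborhood of $0$. For all $L,T,\eps>0$ there is $\delta>0$ with the following property. If $y_0,y_T\in H^1_0(0,L)$ have norm at most $\delta$, then \eqref{sys} has a solution with
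\[
y(T)=y_T,\qquad \|u\|_{L^2(0,T)}+\|y\|_{L^\infty((0,T)\times(0,L))}\le\eps .
\]
\end{theorem}

The linear estimates degenerate as $L$ approaches $\mathcal N$. Niu and Xiang study this in \cite{NX26}, and they ask in \cite[Section 2]{NX25} how it extends to the nonlinear case. For a non-quadratic flux, the controllable neighborhood does not shrink.

\begin{corollary}\label{cor:unif}
In the Main Theorem, for given $T$ and $\eps$, one radius $\delta$ works for all lengths in a given compact subset of $(0,\infty)$.
\end{corollary}

\begin{remark}
The Main Theorem applies to $f=y^2/2+e^{-1/y^2}$, whose power series expansion at the origin agrees with that of KdV at every order. So no such expansion can decide controllability in $L^2$. Any proof of the $L^2$ obstruction for KdV must use the exact form of the flux, as the proof in \cite{ZL26} does.
\end{remark}

\subsection{Strategy of the proof}

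Let $\Phi$ be the vector formed by a basis of the linear solutions with values in $M$. The motion of $y$ along $M$ is measured by
\[
\J(y)=\int_0^T\!\!\int_0^Lf(y)\,\p_x\Phi\,dx\,dt .
\]
We construct solutions with small controls for which $\J$ covers a neighborhood of $0$. We replace the expansion in amplitude by an expansion in the wavelength $h$. A short wave packet of fixed amplitude has a small control, and it crosses the interval in a time of order $h^2$.

\subsubsection{Crossing packets}
A single packet contributes nothing to $\J$ at order $h^2$, because $\int_0^L\p_x\Phi\,dx=0$. Packets of different speeds that meet at a point $x_0$ contribute a multiple of $h^2\p_x\Phi(t,x_0)$. These vectors generate all directions. Using a five-wave resonance of the Airy equation, we show that the multiple can be made nonzero unless $f$ is a polynomial of degree at most three.

\subsubsection{The cubic flux is degenerate}
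For $f=c_2y^2+c_3y^3$, the first effects appear at order $h^4$, which is also the order of the quadratic drift. We let a packet run over a weak and much slower pulse located at $x=L$. The pulse has scale $\nu$, with $h\ll\nu\ll1$. An exact identity for a primitive of $y$ bounds all the unwanted terms by $Ch^4$, while the interaction has size $c_3\nu^{-1/2}h^4$.

\subsubsection{Related ideas}
Solving first modulo $M$, and then applying a finite-dimensional fixed point theorem, follows \cite{CC04,Cer07}. The role of the control norm in quadratic obstructions was brought out by Beauchard and Marbach \cite{BM18,BM20}. Bournissou \cite{Bou22} used a cubic term to overcome a quadratic drift for a bilinear Schr\"odinger equation; this is the closest precedent. Estimates in $L^2(0,T;H^{-1})$ play a related role in \cite{CKN24}, and weighted moments of primitives appear in \cite{ZL26}. Our packets are those of geometric optics \cite{JMR93}. Probing a nonlinearity by intersecting waves is an idea from inverse problems \cite{KLU18}.

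\subsection{Organization of the article}

Section~\ref{sec:prep} reduces the problem to the study of $\J$. Section~\ref{sec:waves} constructs the packets and the pulses. Section~\ref{sec:cross} treats fluxes with $f^{(4)}\not\equiv0$, and Section~\ref{sec:cubic} treats cubic fluxes. The proofs are completed in Section~\ref{sec:proof}.

\section{Some preparations for the proof}\label{sec:prep}

Fix $L,T>0$. We write $I=(0,L)$, $Q=(0,T)\times I$, $L^pV=L^p(0,T;V)$, and
\[
K=\p_t+\p_x+\p_x^3,\qquad \|z\|_\X=\|z\|_{L^\infty H^{-1}}+\|z\|_{L^2(Q)} .
\]
The inequality $\|y\|_{L^\infty}^2\le2\|y\|_{L^2}\|y_x\|_{L^2}$ on $H^1_0$ gives
\begin{equation}\label{embed}
\E\hookrightarrow L^4L^\infty\cap L^6(Q).
\end{equation}
Under \eqref{growth}, it follows that $f(y)\in L^1H^1\cap L^2(Q)$ for every $y\in\E$.

\subsection{The linear system}

Let $Ay=-y'-y'''$ with domain $\{y\in H^3(I):y(0)=y(L)=y'(L)=0\}$. We use the following linear results of \cite{Ros97}; see also \cite[Section 1]{CC09} for (R3).

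\begin{itemize}
\item[(R1)] The operator $A$ generates a contraction semigroup $S(t)$ on $L^2(I)$. For $e\in L^2(I)$, $v\in L^2(0,T)$ and $g\in L^1L^2$, the system
\begin{equation}\label{lin}
Kz=g,\qquad z(t,0)=z(t,L)=0,\qquad z_x(t,L)=v(t),\qquad z(0)=e
\end{equation}
has a unique mild solution $z\in\E$. This solution, and its trace $z_x(\cdot,0)\in L^2(0,T)$, depend boundedly on $(e,v,g)$.
\item[(R2)] Let $M$ be the real span of the real and imaginary parts of the solutions of
\[
\varphi'''+\varphi'=ip\varphi,\qquad \varphi=\varphi'=0\text{ at }0\text{ and }L,\qquad p\in\R .
\]
Then $d=\dim M$ is finite, and $d>0$ if and only if $L\in\mathcal N$.
\item[(R3)] Let $H=M^\perp$ and $g=0$. In any positive time, every $e\in H$ can be steered to $0$ by a control that depends linearly and boundedly on $e$.
\end{itemize}

A solution of \eqref{sys} is a function $y\in\E$ that solves \eqref{lin} with $g=-\p_xf(y)$. The spaces $M$ and $H$ are invariant under $S(t)$ and under the reflection $x\mapsto L-x$. This reflection conjugates $S(t)$ to $S(t)^*$.

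Let $\Phi=(\Phi^1,\dots,\Phi^d)$ be a basis of the real solutions generated by the modes $e^{-ipt}\varphi(x)$. For each $t$, the functions $\Phi^i(t)$ form a basis of $M$, and
\begin{equation}\label{Phi}
K\Phi=0,\qquad \Phi=\Phi_x=\Phi_{xxx}=0\quad\text{at }x=0,L .
\end{equation}
Testing \eqref{sys} against $\Phi$ gives
\begin{equation}\label{moment}
\int_Iy(T)\Phi(T)\,dx-\int_Iy_0\Phi(0)\,dx=\J(y):=\iint_Qf(y)\Phi_x\,dx\,dt\in\R^d .
\end{equation}

\begin{lemma}\label{lem:span}
{\rm(i)} For each $t$, the convex cone generated by the vectors $\Phi_x(t,x)$, $x\in I$, is $\R^d$.

{\rm(ii)} The vectors $\Phi_{xx}(t,L)$, with $t$ in any nonempty open interval, span $\R^d$.
\end{lemma}

\begin{proof}
Let $\gamma\in\R^d$. Suppose that $\gamma\cdot\Phi_x(t,\cdot)\ge0$ on $I$. Since $\gamma\cdot\Phi(t,\cdot)$ vanishes at both ends, it vanishes identically, and $\gamma=0$. So the cone lies in no half-space, which proves (i).

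Write $\gamma\cdot\Phi=\sum e^{-ipt}\varphi_p(x)$ with distinct frequencies $p$. If $\gamma\cdot\Phi_{xx}(\cdot,L)$ vanishes on an interval, then $\varphi_p''(L)=0$ for each $p$. Thus each $\varphi_p$ has zero Cauchy data at $L$, and $\gamma=0$.
\end{proof}

\subsection{Linear estimates}

For $F\in L^1H^1$, put $\D F(t)=-\int_0^tS(t-s)\p_xF(s)\,ds$.

\begin{lemma}\label{lem:duh}
Let $z$ solve \eqref{lin} with $v=0$. Whenever the right-hand sides are finite,
\begin{align}
\|z\|_\E&\le C\big(\|e\|_{L^2}+\|g\|_{L^2H^{-1}}\big),\label{est0}\\
\|z\|_{C([0,T];H^1_0)}&\le C\big(\|e\|_{H^1_0}+\|g\|_{L^2(Q)}\big).\label{est1}
\end{align}
Moreover,
\begin{equation}\label{estD}
\|\D F\|_\E\le C\|F\|_{L^2(Q)},\qquad \|\D F\|_\X\le C\|F\|_{L^1L^2}.
\end{equation}
\end{lemma}

\begin{proof}
By density, we may take $e$ and $g$ smooth and compactly supported. The multiplier $2(1+x)z$ gives
\[
\frac d{dt}\int_I(1+x)z^2+3\int_Iz_x^2+z_x(t,0)^2=\int_Iz^2+2\int_I(1+x)zg .
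\]
This proves \eqref{est0}, and hence the first bound in \eqref{estD}.

The function $Az$ is the solution with data $(Ae,Ag)$. Therefore \eqref{est0} also gives
\[
\|z(t)\|_{H^3}\le C\big(\|e\|_{H^3_0}+\|g\|_{L^2H^2_0}\big).
\]
We interpolate between the two bounds at fixed $t$. By \cite[Chapter 1]{LM72},
\[
[L^2,H^3_0]_{1/3}=H^1_0,\qquad [H^{-1},H^2_0]_{1/3}=L^2,\qquad [L^2,H^3]_{1/3}=H^1 .
\]
This gives \eqref{est1}. By reflection, \eqref{est1} also holds for $S^*$.

Finally, let $t\le T$, $\phi\in H^1_0$ and $\gamma\in L^2(Q)$. Set $\psi(s)=S^*(t-s)\phi+\int_s^tS^*(\sigma-s)\gamma(\sigma)\,d\sigma$. Then
\[
(\D F(t),\phi)+\int_0^t(\D F,\gamma)\,ds=\int_0^t(F,\psi_x)\,ds .
\]
The right-hand side is bounded by $C\|F\|_{L^1L^2}(\|\phi\|_{H^1_0}+\|\gamma\|_{L^2(Q)})$. This proves the second bound in \eqref{estD}.
\end{proof}

The next lemma provides one steering operator that works in both $L^2$ and $H^1$.

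\begin{lemma}\label{lem:steer}
There is a linear map $(e_0,e_T)\mapsto\zeta=\Gamma(e_0,e_T)$ on $L^2(I)^2$ such that $\zeta$ solves \eqref{lin} with $g=0$ and some control $v$, and
\[
\zeta(0)=e_0,\qquad \zeta(T)-e_T\in M,\qquad \|\zeta\|_\E+\|v\|_{L^2}\le C\big(\|e_0\|_{L^2}+\|e_T\|_{L^2}\big).
\]
If $e_0,e_T\in H^1_0$, then $\|\zeta\|_{L^\infty H^1}\le C(\|e_0\|_{H^1}+\|e_T\|_{H^1})$.
\end{lemma}

\begin{proof}
For $e\in H$, let $Z(t;e)$ be the trajectory given by (R3) in time $T/2$, extended by zero. Let $\chi$ be smooth, equal to $1$ near $t=0$ and to $0$ for $t\ge T/4$. Put $q(s)=\chi'(s)S(s)e\in H$ and
\[
\zeta[e](t)=\chi(t)S(t)e-\int_0^tZ(\sigma;q(t-\sigma))\,d\sigma .
\]
By Duhamel's formula, $\zeta[e]$ is a controlled trajectory from $e$ to $0$, with the required $L^2$ bounds.

If $e\in D(A)\cap H$, then $q$ is $C^1$ with values in $H$ and vanishes near $s=0$. Hence $\p_t\zeta[e]$ is bounded in $L^2$, and the equation bounds $\zeta[e](t)$ in $H^3$. The projection $P_H$ preserves $D(A)$. Therefore $e\mapsto\zeta[P_He](t)$ is bounded from $L^2$ to $L^2$ and from $H^3_0$ to $H^3$, uniformly in $t$. By interpolation it is bounded from $H^1_0$ to $H^1$.

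The map $(t,x)\mapsto(T-t,L-x)$ preserves the equation. By the trace estimate in (R1), it sends controlled trajectories to controlled trajectories. It thus provides a trajectory from $0$ to $P_He_T$ with the same bounds. We add this trajectory to $\zeta[P_He_0]+S(\cdot)P_Me_0$.
\end{proof}

\subsection{Reduction to the directions in $M$}

\begin{definition}
Let $R\ge1$ and $0<h<1$. A smooth function $Y$ on $\overline Q$ is \emph{$(R,h)$-admissible} if $KY=0$, $Y(t,0)=Y(t,L)=0$, and
\begin{gather*}
\|Y\|_{L^\infty(Q)}+\|Y\|_{L^2H^1}\le R,\qquad \|Y\|_{L^2L^\infty}\le Rh,\\
\|Y(t)\|_{H^1}\le Rh^2\quad\text{for }t\in\{0\}\cup[T/2,T].
\end{gather*}
\end{definition}

\begin{proposition}\label{prop:red}
Let $f$ satisfy \eqref{growth}. There are $C,h_0>0$, depending only on $f,L,T,R$, with the following property. Let $h\le h_0$, let $Y$ be $(R,h)$-admissible, and let $\|y_0\|_{L^2}+\|y_T\|_{L^2}\le h^2$. Then \eqref{sys} has a solution $y=Y+z$ such that $y(T)-y_T\in M$ and
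\begin{equation}\label{zest}
\|z\|_\E\le Ch,\qquad \|z\|_\X+\|f(y)\|_{L^1L^2}+\|u-Y_x(\cdot,L)\|_{L^2(0,T)}\le Ch^2 .
\end{equation}
The solution $y\in\E$ depends continuously on $Y\in C^1(\overline Q)$.

If, in addition, $f'$ is bounded and $\|y_0\|_{H^1_0}+\|y_T\|_{H^1_0}\le1$, then
\begin{equation}\label{zsup}
\|z\|_{L^\infty(Q)}\le Ch^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We look for a fixed point of
\[
\Lambda(z)=\D F+\Gamma\big(y_0-Y(0),\;y_T-Y(T)-\D F(T)\big),\qquad F=f(Y+z).
\]
Since $|Y|\le R$, condition \eqref{growth} gives
\begin{align}
|f(Y+z)|&\le C(Y^2+z^2+|z|^3),\label{f1}\\
|f(Y+z)-f(Y+z')|&\le C(|Y|+|z|+|z'|+z^2+z'^2)\,|z-z'| .\label{f2}
\end{align}
By \eqref{embed} and Lemmas~\ref{lem:duh} and~\ref{lem:steer}, on the unit ball of $\E$ we have
\begin{align*}
\|\Lambda(z)\|_\E&\le C_1h+C\|z\|_\E^2,\\
\|\Lambda(z)-\Lambda(z')\|_\E&\le C(h+\|z\|_\E+\|z'\|_\E)\|z-z'\|_\E .
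\end{align*}
For small $h$, the map $\Lambda$ sends the ball of radius $2C_1h$ into the ball of radius $\frac32C_1h$, with Lipschitz constant at most $\frac12$. Its fixed point $z$ depends continuously on $Y$. The function $y=Y+z$ solves \eqref{sys}, and $y(T)-y_T\in M$.

By \eqref{f1}, $\|F\|_{L^1L^2}\le Ch^2$. Hence $\|\D F\|_\X\le Ch^2$. To estimate $\D F(T)$, write $F_1=F\mathbf 1_{t<T/2}$ and $F_2=F-F_1$. The norm $\|\D F_1(t)\|_{L^2}$ is nonincreasing for $t\ge T/2$, so
\[
\|\D F_1(T)\|_{L^2}\le C\|\D F_1\|_{L^2(Q)}\le Ch^2 .
\]
Since $Y=O(h^2)$ for $t\ge T/2$, we also have $\|\D F_2(T)\|_{L^2}\le C\|F_2\|_{L^2(Q)}\le Ch^2$. Both arguments of $\Gamma$ are therefore $O(h^2)$ in $L^2$. This proves \eqref{zest}.

If $f'$ is bounded, then $\|\p_xF\|_{L^2(Q)}\le C\|y\|_{L^2H^1}\le C$. By \eqref{est1} and Lemma~\ref{lem:steer}, $\|z\|_{L^\infty H^1}\le C$. Together with $\|z\|_{L^\infty L^2}\le Ch$, this gives \eqref{zsup}.
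\end{proof}

By \eqref{moment}, the target is reached exactly when $\J(y)$ takes one prescribed small value. It remains to choose $Y$.

\section{High-frequency solutions of the linear system}\label{sec:waves}

For $k\ge2$, let $\tau(k)=k^3-k$. The roots of $\lambda^3+\lambda+i\tau(k)=0$ are $ik$ and
\[
\lambda_\pm=-\frac{ik}2\pm\sqrt{\frac{3k^2}4-1}.
\]
They satisfy $\pm\re\lambda_\pm\ge k/2$. Define
\begin{equation}\label{E}
E(k,x)=\frac{e^{ikx}}{ik}-\alpha(k)\frac{e^{\lambda_-x}}{\lambda_-}-\beta(k)e^{ikL}\frac{e^{\lambda_+(x-L)}}{\lambda_+},
\end{equation}
where $\alpha$ and $\beta$ are chosen so that $E_x(k,0)=E_x(k,L)=0$. These conditions read
\[
\alpha+e^{(ik-\lambda_+)L}\beta=1,\qquad e^{(\lambda_--ik)L}\alpha+\beta=1 .
\]
So $\alpha-1$ and $\beta-1$ decay exponentially in $k$, together with all their derivatives. We have $K(e^{i\tau(k)t}E)=0$ and $|\p_x^jE|\le Ck^{j-1}$ for $j\le3$.

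Since $\tau'(k)\ge2k^2$, Plancherel's theorem gives
\begin{equation}\label{planch}
\Big\|\int m(k)e^{i\tau(k)t}\,dk\Big\|_{L^2(\R_t)}\le C\|k^{-1}m\|_{L^2}
\end{equation}
for $m$ supported in $[2,\infty)$.

\subsection{Wave packets}

Let $n\in\N^*$ and $0<h\le1/4$. Let $a\in C_c^\infty(\R)$ be real, and write $a(x)=\int\hat a(\xi)e^{i\xi x}d\xi$. Fix $\chi\in C_c^\infty((-\frac12,\frac12);[0,1])$ equal to $1$ near $0$. Set
\[
W[n,a](t,x)=\re\int\hat a(\xi)\chi(h\xi)e^{i\tau(k)t}E(k,x)\,d\xi,\qquad k=\frac nh+\xi,
\]
and $Y[n,a]=\p_xW[n,a]$. Both functions are annihilated by $K$, and $Y[n,a]$ vanishes at $x=0,L$. We use the variables
\[
s=\frac t{h^2},\qquad X=\frac xh-hs,\qquad S=\frac sh,\qquad \vartheta_n=nX+n^3S=\frac nhx+\tau\Big(\frac nh\Big)t .
\]

\begin{lemma}\label{lem:packet}
Let $W=W[n,a]$ and $Y=Y[n,a]$. With $C_0$ depending only on $L$,
\begin{equation}\label{size}
\|Y\|_{L^\infty}\le C_0\|\hat a\|_{L^1},\qquad \sup_{x\in\overline I}\|Y_x(\cdot,x)\|_{L^2(\R)}\le C_0\|a\|_{L^2}.
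\end{equation}
For every $N$, with $\langle s\rangle=1+|s|$ and $\delta_x=\min(x,L-x)$,
\begin{gather}
h^{-1}|W|+|Y|+h|Y_x|\le C_N\langle s\rangle^{-N},\label{decay}\\
\big|Y-a(x+3n^2s)\cos\vartheta_n\big|+\Big|\frac Wh-\frac{a(x+3n^2s)}n\sin\vartheta_n\Big|\le C_N\langle s\rangle^{-N}\big(h+e^{-\delta_x/4h}\big).\label{wkb}
\end{gather}
The constants $C_N$ are independent of $h$, and uniform for $a$ in a bounded subset of $C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
The bounds \eqref{size} follow from $|E_x|\le C$, $|E_{xx}|\le Ck$ and \eqref{planch}. Next,
\[
\tau(k)t=\tau(n/h)t+sp_h(\xi),\qquad p_\eta(\xi)=3n^2\xi+3n\eta\xi^2+\eta^2(\xi^3-\xi).
\]
Let $0\le\eta\le h$ and $|h\xi|\le\frac12$. Then $p_\eta'=3(n+\eta\xi)^2-\eta^2\ge\frac12$, and all derivatives of $p_\eta$ are bounded. Suppose that $m(\xi)$ and each of its derivatives are bounded by $\kappa$ times a polynomial in $\xi$. Repeated integration by parts gives
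\begin{equation}\label{nsp}
\Big|\int\hat a(\xi)\chi(h\xi)m(\xi)e^{isp_\eta(\xi)}\,d\xi\Big|\le C_N\kappa\langle s\rangle^{-N}.
\end{equation}
Applied to $h^{-1}E$, $E_x$ and $hE_{xx}$, this proves \eqref{decay}. For the last two terms of \eqref{E}, it applies with $\kappa=e^{-\delta_x/4h}$.

In the first term of \eqref{E} we make three replacements. We replace $(hk)^{-1}$ by $n^{-1}$. We replace $p_h$ by $p_0=3n^2\xi$, using
\[
e^{isp_h}-e^{isp_0}=is\int_0^h(\p_\eta p_\eta)e^{isp_\eta}\,d\eta .
\]
Finally, we remove the cutoff $\chi$. Each step costs $O(h\langle s\rangle^{-N})$: the first two by \eqref{nsp}, and the last because $\hat a$ is a Schwartz function. What remains are the leading terms in \eqref{wkb}.
\end{proof}

We write $\langle\cdot\rangle_{\mathbb T^2}$ for the average over $(X,S)\in(\R/2\pi\mathbb Z)^2$, treated as independent variables.

\begin{lemma}\label{lem:avg}
Let $Y=\sum_nY[n,a_n]$ and $W=\sum_nW[n,a_n]$ be finite sums. Let $G\in C^\infty(\R^2)$ with $G(0,0)=0$, let $\phi\in C^\infty(\overline Q)$, and let $t_*\in(0,T)$. Then
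\[
\iint_QG(Y,W/h)(t-t_*,x)\,\phi(t,x)\,dx\,dt=h^2\int_\R\!\int_I\overline G(s,x)\,\phi(t_*,x)\,dx\,ds+O(h^3),
\]
where
\[
\overline G(s,x)=\Big\langle G\Big(\sum_na_n(x+3n^2s)\cos\vartheta_n,\ \sum_n\frac{a_n(x+3n^2s)}n\sin\vartheta_n\Big)\Big\rangle_{\mathbb T^2}.
\]
The error is uniform for the $a_n$ in a bounded subset of $C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
By \eqref{wkb}, replacing $Y$ and $W/h$ by their leading terms costs $O(h^3)$. The integrand is then supported in a bounded range of $s$, so we may replace $\phi(t,x)$ by $\phi(t_*,x)$.

Expand in Fourier series in $(X,S)$. The coefficients are smooth in $(s,x)$ and decay rapidly. For a nonzero mode $e^{i(jX+lS)}$, we integrate by parts in $x$ if $j\ne0$, and in $s$ if $j=0$. Each such mode gains a factor $h$.
\end{proof}

\subsection{Boundary pulses}

Fix a real function $\varrho\in C_c^\infty((1,2))$ with $\int\varrho(\xi)\xi^{-2}d\xi=-\frac23$. For $0<\nu\le\frac12$, let
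\[
B^\nu(t,x)=\nu^{-3/2}\re\int\varrho(\nu k)e^{i\tau(k)t-ikL}E(k,x)\,dk .
\]
Then $KB^\nu=0$, and $\p_xB^\nu$ vanishes at $x=0,L$.

\begin{lemma}\label{lem:pulse}
As $\nu\to0$, the following hold.
\begin{itemize}
\item[(i)] $\sup_{x\in\overline I}\|B^\nu(\cdot,x)\|_{L^2(\R)}=O(1)$.
\item[(ii)] For each $t_0>0$, $\sup_{|t|\ge t_0}\|B^\nu(t)\|_{C^2(\overline I)}\to0$.
\item[(iii)] For $\psi\in C^\infty(\overline I)$, $\int_IB^\nu(0,x)\psi(x)\,dx=\nu^{-1/2}\psi(L)+O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{planch}, the square of the norm in (i) is at most $C\nu^{-3}\int_{1/\nu}^{2/\nu}k^{-4}dk\le C$. For (ii), each integration by parts in $k$ gains a factor $\nu^2/t_0$.

For (iii), we integrate by parts in $x$ and use $\lambda_+=ke^{-i\pi/6}+O(k^{-1})$. For a constant $c\in\mathbb C$,
\[
e^{-ikL}\int_IE(k,x)\psi(x)\,dx=-\frac{1+e^{i\pi/3}}{k^2}\psi(L)+c\,\frac{e^{-ikL}}{k^2}\psi(0)+O(k^{-3}).
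\]
Since $\re(1+e^{i\pi/3})=\frac32$, the first term contributes $\nu^{-1/2}\psi(L)$. The second term oscillates in $k$. It and the remainder contribute $O(\nu^{1/2})$.
\end{proof}

\section{Crossing packets}\label{sec:cross}

In this section and the next, $L\in\mathcal N$, and $\B$ is the closed unit ball of $\R^d$. Given a family $(Y_\theta)_{\theta\in\B}$ of admissible functions, we denote by $y_\theta$ the solution from Proposition~\ref{prop:red}.

\begin{proposition}\label{prop:cross}
Let $f$ satisfy \eqref{growth}, with $f^{(4)}\not\equiv0$, and let $\eps>0$. There is $R$ such that, for all small $h$, there are a number $\mu\ne0$ and a continuous map $\B\ni\theta\mapsto Y_\theta\in C^1(\overline Q)$ with $(R,h)$-admissible values satisfying
\begin{equation}\label{cover}
\|\p_xY_\theta(\cdot,L)\|_{L^2(0,T)}\le\eps,\qquad |\J(y_\theta)-\mu\theta|\le\frac{|\mu|}4 .
\end{equation}
This holds for all $\theta\in\B$ and all data with $\|y_0\|_{L^2}+\|y_T\|_{L^2}\le h^2$.

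If $f^{(4)}$ does not vanish identically on any neighborhood of $0$, we can also require $\|Y_\theta\|_{L^\infty}\le\eps$.
\end{proposition}

\subsection{The interaction coefficient}

We use the wave numbers $\mathbf n=\{1,5,7,8,9,31\}$. The reason is the resonance
\begin{equation}\label{res}
1+5+9=7+8,\qquad 1^3+5^3+9^3=7^3+8^3 .
\end{equation}
For $r\in\R^{\mathbf n}$, with canonical basis $(e_n)$, define
\[
\G(r)=\Big\langle f\Big(\sum_{n\in\mathbf n}r_n\cos\vartheta_n\Big)\Big\rangle_{\mathbb T^2},\qquad \G^\circ(r)=\G(r)-\sum_{n\in\mathbf n}\G(r_ne_n).
\]
The function $\G^\circ$ vanishes when at most one $r_n$ is nonzero. For real profiles $P_n\in C_c^\infty(\R)$, put
\[
\I(P)=\iint_{\R^2}\G^\circ\big((P_n(x+3n^2s))_{n\in\mathbf n}\big)\,dx\,ds .
\]
The integrand has compact support, because the speeds $3n^2$ are distinct.

\begin{lemma}\label{lem:inter}
Suppose that $f^{(4)}\not\equiv0$ on $[-r_0,r_0]$. Then there are profiles with $\I(P)\ne0$ and $\sum_n\|\hat P_n\|_{L^1}\le C_2r_0$, where $C_2$ is an absolute constant.
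\end{lemma}

\begin{proof}
For a continuous function $g$ and $r>0$, let
\[
\bar g(r)=\frac1{2\pi}\int_0^{2\pi}g(r\cos\vartheta)\,d\vartheta=\frac1\pi\int_0^r\frac{g(y)+g(-y)}{\sqrt{r^2-y^2}}\,dy .
\]
By Abel's inversion formula, if $\bar g=0$ on $(0,r_0]$, then $g$ is odd on $[-r_0,r_0]$. If $f^{(4)}$ and $f^{(5)}$ were both odd there, then $f^{(5)}$ would also be even. Thus $f^{(4)}$ would be constant and odd, hence zero. So there is $r\in(0,r_0]$ at which $\overline{f^{(4)}}(r)$ or $\overline{f^{(5)}}(r)$ is nonzero.

Fix $q\in C_c^\infty((-1,1))$ with $q\ge0$ and $q(0)>0$. Fix $\tilde q\in C_c^\infty(\R)$ such that $\tilde q(x+3\cdot31^2s)=1$ on the compact set $\{|x+3s|\le1,\ |x+75s|\le1\}$. Take $P_{31}=r\tilde q$, and $P_n=\delta_nq$ for $n\ne31$. Then $\I(P)$ is a smooth function of the five amplitudes $\delta_n$.

The terms $\G(r_ne_n)$ disappear from any derivative that involves two different amplitudes. Therefore, at $\delta=0$,
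\[
\p_{\delta_1}\p_{\delta_5}\p_{\delta_7}\p_{\delta_8}\p_{\delta_9}\I=\Big\langle f^{(5)}(r\cos\vartheta_{31})\prod_{n\ne31}\cos\vartheta_n\Big\rangle_{\mathbb T^2}\iint_{\R^2}\prod_{n\ne31}q(x+3n^2s)\,dx\,ds .
\]
The frequencies in $X$ of the product of cosines have modulus at most $30$. Those of $f^{(5)}(r\cos\vartheta_{31})$ are multiples of $31$. So the average factors as $\overline{f^{(5)}}(r)\,\langle\prod_{n\ne31}\cos\vartheta_n\rangle_{\mathbb T^2}$.

The last factor equals $2^{-5}$ times the number of choices of signs with $\sum\pm n=\sum\pm n^3=0$. It is positive by \eqref{res}. Hence the derivative is a positive multiple of $\overline{f^{(5)}}(r)$.

The same computation with $\cos^2\vartheta_1\cos^2\vartheta_5$ shows that $\p_{\delta_1}^2\p_{\delta_5}^2\I$, at $\delta=0$, is a positive multiple of $\overline{f^{(4)}}(r)$. One of the two derivatives is nonzero. So $\I(P)\ne0$ for some arbitrarily small $\delta$.
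\end{proof}

\subsection{Proof of Proposition \ref{prop:cross}}

\emph{Step 1: the meeting points.} Let $t_*=T/4$. By Lemma~\ref{lem:span}(i), there are points $x_1,\dots,x_J\in I$ such that the vectors $v_j=\Phi_x(t_*,x_j)$ generate $\R^d$ as a convex cone. In particular, the $v_j$ span $\R^d$ and satisfy a linear relation with strictly positive coefficients. Add a large multiple of this relation to a linear right inverse of $c\mapsto\sum c_jv_j$. We obtain affine functions $c_j$ with
\[
c_j(\theta)>0,\qquad \sum_jc_j(\theta)v_j=\theta\qquad(\theta\in\B).
\]

\emph{Step 2: the envelopes.} Take $P$ from Lemma~\ref{lem:inter}. For small $\ell>0$, put $\ell_j=\ell\sqrt{c_j(\theta)}$ and $s_j=j(L+1)$. Define
\begin{gather*}
a_n^j(\xi)=P_n\Big(\frac{\xi-x_j-3n^2s_j}{\ell_j}\Big),\qquad a_n=\sum_{j=1}^Ja_n^j,\\
Y_\theta(t,x)=\sum_{n\in\mathbf n}Y[n,a_n](t-t_*,x).
\end{gather*}
By \eqref{size},
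\[
\|\p_xY_\theta(\cdot,L)\|_{L^2}\le C\ell^{1/2},\qquad \|Y_\theta\|_{L^\infty}\le C_0C_2Jr_0 .
\]
The number $J$ does not depend on $r_0$. So the second bound is at most $\eps$ if $r_0$ can be taken small.

Let $x\in I$ and let $\ell$ be small. Then $a^j_n(x+3n^2s)\ne0$ forces $|s-s_j|\le(L+1)/3$. Thus groups with different indices $j$ never meet inside $I$. Moreover, the integral $\int_\R\G(a_n^j(x+3n^2s)e_n)\,ds$ does not depend on $x$, and $\int_I\Phi_x\,dx=0$. So we may replace $\G$ by $\G^\circ$ in each group. Rescaling around $(s_j,x_j)$ gives
\begin{align}
\int_\R\!\int_I\G\big((a_n(x+3n^2s))_n\big)\Phi_x(t_*,x)\,dx\,ds&=\sum_j\ell_j^2\big(\I(P)v_j+O(\ell)\big)\notag\\
&=\ell^2\big(\I(P)\theta+O(\ell)\big),\label{limit}
\end{align}
uniformly in $\theta$. We fix $\ell$ so small that $C\ell^{1/2}\le\eps$ and the last $O(\ell)$ is at most $|\I(P)|/8$.

\emph{Step 3: the limit $h\to0$.} The envelopes now range over a bounded subset of $C_c^\infty(\R)$, and they depend continuously on $\theta$. By Lemma~\ref{lem:packet}, $Y_\theta$ is $(R,h)$-admissible for a fixed $R$, and $\|Y_\theta\|_{L^1L^2}\le Ch^2$. Write $y_\theta=Y_\theta+z$. By \eqref{f2}, \eqref{embed} and \eqref{zest},
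\[
\|f(y_\theta)-f(Y_\theta)\|_{L^1(Q)}\le C\big(\|Y_\theta\|_{L^1L^2}\|z\|_{L^\infty L^2}+\|z\|_{L^2(Q)}^2+\|z\|_\E^3\big)\le Ch^3 .
\]
By Lemma~\ref{lem:avg}, $\J(y_\theta)$ equals $h^2$ times the integral in \eqref{limit}, up to an error $O(h^3)$. This proves \eqref{cover} with $\mu=h^2\ell^2\I(P)$, for all small $h$. \qed

\section{The cubic flux}\label{sec:cubic}

In this section $\Pi(y)=c_2y^2+c_3y^3$, with $c_3\ne0$.

\begin{proposition}\label{prop:cubic}
Let $\eps>0$ and $f=\Pi$. Then the conclusion of Proposition~\ref{prop:cross} holds, including the bound $\|Y_\theta\|_{L^\infty}\le\eps$.

It also holds if $f$ has compact support and $f=\Pi$ on $[-2\eps,2\eps]$, provided that the data satisfy in addition $\|y_0\|_{H^1_0}+\|y_T\|_{H^1_0}\le1$.
\end{proposition}

\subsection{An identity for the primitive}

Define the $\R^d$-valued functions
\[
g(t,x,y)=\frac{2c_2}3\Pi(y)\Phi+3c_3y^2\Phi_{xx},\qquad \Psi=\frac{2c_2^2}3\Phi+3c_3\Phi_{xx}.
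\]
Thus $\Psi$ is the coefficient of $y^2$ in $g$.

\begin{lemma}\label{lem:id}
Let $w\in C([0,T];H^1)$ satisfy $y:=w_x\in\E$ and $Kw=-\Pi(y)$. Then
\begin{multline}\label{id}
\iint_Q\Pi(y)\Phi_x=-\iint_Qw\,g(t,x,y)-c_3\iint_Qw^2\Pi(y)\Phi_x\\
-\frac{c_2}3\int_0^T\big[w^2\Phi_{xx}\big]_{x=0}^{x=L}dt-\frac13\Big[\int_I\big(c_2w^2\Phi+c_3w^3\Phi_x\big)dx\Big]_{t=0}^{t=T}.
\end{multline}
\end{lemma}

\begin{proof}
Let $G$ be a polynomial, and let $\phi$ be a component of $\Phi$ or of $\Phi_x$. Then $K\phi=0$, and $\phi$ vanishes at $x=0,L$. We have $w_t\in L^2H^{-1}$ and $G'(w)\phi\in C([0,T];H^1_0)$. Hence the chain rule applies, and the equation gives
\[
\frac d{dt}\int_IG(w)\phi=\int_IG(w)\phi_t-\int_I(y+\Pi(y))G'(w)\phi+\int_Iy_x\,(G'(w)\phi)_x .
\]
We integrate by parts in $x$, using $y\in H^1_0$ and $K\phi=0$. This yields
\[
\frac d{dt}\int_IG(w)\phi=-\int_IG'(w)\Pi(y)\phi-\frac32\int_IG''(w)y^2\phi_x-\frac12\int_IG'''(w)y^3\phi-\big[G(w)\phi_{xx}\big]_0^L .
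\]
Take $(G,\phi)=(w^2,\Phi)$ and $(G,\phi)=(w^3,\Phi_x)$. By \eqref{Phi},
\begin{align*}
\frac d{dt}\int_Iw^2\Phi&=-2\int_Iw\Pi(y)\Phi-3\int_Iy^2\Phi_x-\big[w^2\Phi_{xx}\big]_0^L,\\
\frac d{dt}\int_Iw^3\Phi_x&=-3\int_Iw^2\Pi(y)\Phi_x-9\int_Iwy^2\Phi_{xx}-3\int_Iy^3\Phi_x .
\end{align*}
Multiply these by $c_2/3$ and $c_3/3$, add, and integrate in time.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cubic}}

\emph{Step 1: the family.} Fix a real $a\in C_c^\infty(\R)$ with $a\ne0$ and
\[
dC_0\big(\|a\|_{L^2}+\|\hat a\|_{L^1}\big)\le\eps/2 .
\]
Put $\sigma=\|a\|_{L^2}^2/6$. We have $\Psi(t,L)=3c_3\Phi_{xx}(t,L)$. By Lemma~\ref{lem:span}(ii), there are distinct times $t_1,\dots,t_d\in(0,T/2)$ such that the vectors $\Psi(t_j,L)$ form a basis of $\R^d$. Define linear forms $b_j$ by
\[
-\sigma\sum_jb_j(\theta)\Psi(t_j,L)=\theta .
\]
Set
\[
W=\sum_jW[1,a](t-t_j,x),\qquad B=\sum_jb_j(\theta)B^\nu(t-t_j,x),\qquad Y_\theta=W_x+h^2B_x .
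\]

We first choose $\nu$ small, and then $h$ small in terms of $\nu$. \emph{In the rest of the proof, the constants $C$ are independent of $\nu$, $h$, $\theta$ and the data.}

By Lemma~\ref{lem:pulse}(ii), $\|B(t)\|_{C^2}\le1$ for $t\in\{0\}\cup[T/2,T]$ when $\nu$ is small. For fixed $\nu$, every norm of $h^2B$ is $O(h^2)$. Lemma~\ref{lem:packet} then shows that, for small $h$, the function $Y_\theta$ is $(R,h)$-admissible with $R$ independent of $\nu$. By \eqref{size}, it also satisfies
\[
\|Y_\theta\|_{L^\infty}\le\eps,\qquad \|\p_xY_\theta(\cdot,L)\|_{L^2}\le\eps .
\]

Write $y=y_\theta=Y_\theta+z$. The constants in \eqref{zest} and \eqref{zsup} do not depend on $\nu$. In the second case of the proposition, \eqref{zsup} gives $|y|\le2\eps$ for small $h$. So $f(y)=\Pi(y)$ in both cases.

\emph{Step 2: a small primitive.} Fix $\rho\in C_c^\infty(I)$ with $\int\rho=1$. Let $\omega^0$ be the primitive of $z$ in $x$ with $\int_I\omega^0\rho=0$. Then $\|\omega^0\|_{L^2}\le C\|z\|_{H^{-1}}$. The distribution $K\omega^0+\Pi(y)$ does not depend on $x$. Testing it against $\rho$ shows that it equals
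\[
\gamma(t)=\int_Iz(\rho+\rho'')+\int_I\Pi(y)\rho .
\]
Put $\omega=\omega^0-\int_0^t\gamma$. Then $\omega_x=z$ and $K\omega=-\Pi(y)$. By \eqref{zest},
\begin{equation}\label{omega}
\|\omega\|_{L^\infty L^2}+\|\omega\|_{L^2H^1}\le Ch^2,\qquad \|\omega\|_{L^\infty(Q)}\le Ch .
\end{equation}

The function $w=W+h^2B+\omega$ satisfies the hypotheses of Lemma~\ref{lem:id}. By \eqref{decay}, Lemma~\ref{lem:pulse}(i)--(ii) and \eqref{omega}, for small $h$,
\begin{gather*}
\|w\|_{L^\infty(Q)}\le Ch,\qquad \|w(0)\|_{L^2}+\|w(T)\|_{L^2}\le Ch^2,\\
\|w(\cdot,0)\|_{L^2(0,T)}+\|w(\cdot,L)\|_{L^2(0,T)}\le Ch^2 .
\end{gather*}
We also have $\|\Pi(y)\|_{L^1(Q)}\le Ch^2$. The last three terms of \eqref{id} are therefore bounded by $Ch^4$:
\begin{equation}\label{J1}
\Big|\J(y)+\iint_Qw\,g(t,x,y)\Big|\le Ch^4 .
\end{equation}

\emph{Step 3: the main term.} Let $V=W_x$ and $e=y-V=z+h^2B_x$. For small $h$, we have $\|e\|_\E\le Ch$ and $\|e\|_{L^2(Q)}^2\le Ch^3$. Since $\|V\|_{L^1L^2}\le Ch^2$,
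\[
\|g(\cdot,y)-g(\cdot,V)\|_{L^1(Q)}\le C\big(\|V\|_{L^1L^2}\|e\|_{L^\infty L^2}+\|e\|_{L^2(Q)}^2+\|e\|_\E^3\big)\le Ch^3 .
\]
As $|w|\le Ch$, we may replace $y$ by $V$ in $g$ in \eqref{J1}, at a cost of $Ch^4$. We now treat the three parts of $w$. The packets are centered at distinct times, so by \eqref{decay} we may apply Lemma~\ref{lem:avg} to each one separately.

First, \eqref{omega} gives
\[
\Big|\iint_Q\omega\,g(\cdot,V)\Big|\le\|\omega\|_{L^\infty L^2}\|g(\cdot,V)\|_{L^1L^2}\le Ch^4 .
\]
Second, $\sin\vartheta\cos^2\vartheta$ and $\sin\vartheta\cos^3\vartheta$ have mean zero. Hence Lemma~\ref{lem:avg} gives
\[
\Big|\iint_QW\,g(\cdot,V)\Big|=h\,\Big|\iint_Q\frac Wh\,g(\cdot,V)\Big|\le Ch^4 .
\]
Third, $\cos^3\vartheta$ has mean zero, and $\int_\R\frac12a(x+3s)^2\,ds=\sigma$. Hence
\[
h^2\iint_QB\,g(\cdot,V)=h^4\sigma\sum_j\int_IB(t_j,x)\Psi(t_j,x)\,dx+O_\nu(h^5).
\]
The last error is at most $h^4$ once $h$ is small in terms of $\nu$.

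By Lemma~\ref{lem:pulse}(ii)--(iii), the $j$th integral equals $\nu^{-1/2}b_j(\theta)\Psi(t_j,L)$, up to an error bounded by $C$. The definition of the $b_j$ now gives
\[
\big|\J(y_\theta)-\nu^{-1/2}h^4\theta\big|\le Ch^4 .
\]
We choose $\nu$ with $\nu^{-1/2}\ge4C$. This proves \eqref{cover} with $\mu=\nu^{-1/2}h^4$, for all small $h$. \qed

\begin{remark}
If $c_3=0$, then $\Psi$ is a multiple of $\Phi$ and vanishes at $x=L$. The large factor $\nu^{-1/2}$ then disappears, in agreement with \cite{ZL26}.
\end{remark}

\section{Small-time local controllability}\label{sec:proof}

\begin{proof}[Proof of the Main Theorem]
If $L\notin\mathcal N$, then $M=\{0\}$. It suffices to apply Proposition~\ref{prop:red} with $Y=0$ and $h$ small.

Let $L\in\mathcal N$. Since $f$ is not quadratic, either $f^{(4)}\not\equiv0$, or $f=c_2y^2+c_3y^3$ with $c_3\ne0$. We apply Proposition~\ref{prop:cross} or Proposition~\ref{prop:cubic}, with $\eps/2$ in place of $\eps$. Fix $h$ so small that, by \eqref{zest}, the control of each $y_\theta$ has norm at most $\eps$.

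Choose $\delta\le h^2$ so small that $\|y_0\|_{L^2}+\|y_T\|_{L^2}\le\delta$ implies
\[
m:=\int_Iy_T\Phi(T)\,dx-\int_Iy_0\Phi(0)\,dx\quad\text{satisfies}\quad|m|\le|\mu|/4 .
\]
The map
\begin{equation}\label{brouwer}
\theta\longmapsto\theta-\mu^{-1}\big(\J(y_\theta)-m\big)
\end{equation}
is continuous. By \eqref{cover}, it sends $\B$ into $\frac12\B$. Brouwer's theorem gives $\theta\in\B$ with $\J(y_\theta)=m$. By \eqref{moment}, $y_\theta(T)-y_T$ is orthogonal to $M$. By Proposition~\ref{prop:red}, it also belongs to $M$. Hence $y_\theta(T)=y_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:germ}]
We may assume $\eps<1$. Multiply $f$ by a compactly supported cutoff equal to $1$ on $[-1,1]$. The new flux satisfies \eqref{growth} and has a bounded derivative. There are two cases. Either $f^{(4)}$ does not vanish identically on any neighborhood of $0$, or $f=c_2y^2+c_3y^3$ near $0$ with $c_3\ne0$. In the second case, we decrease $\eps$ so that this formula holds on $[-\eps,\eps]$.

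We repeat the previous proof, applying the propositions with $\eps/4$ and with the bound $\|Y_\theta\|_{L^\infty}\le\eps/4$. If $L\notin\mathcal N$, we again take $Y=0$. By \eqref{zest} and \eqref{zsup}, for small $h$ the resulting solution satisfies $\|u\|_{L^2}+\|y\|_{L^\infty}\le\eps$. In particular $|y|<1$, so $y$ solves the system with the original flux.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unif}]
By compactness, it is enough to treat lengths $\rho L$ with $L$ fixed and $\rho$ close to $1$. The rescaling $y(t,x)\mapsto y(\rho^3t,\rho x)$ turns the system on $(0,\rho L)$ into \eqref{sys} on $(0,L)$, with $f$ replaced by
\[
f_\eta(y)=f(y)+\eta\,(y+f(y)),\qquad \eta=\rho^2-1 .
\]
Carry out the proof of the Main Theorem for $f$, in time $T/3$ and with control bound $\eps/4$. Keep $h$, $\delta$ and the family $Y_\theta$ fixed.

Replacing $f$ by $f_\eta$ changes the map $\Lambda$ of Proposition~\ref{prop:red}, and its Lipschitz constant, by $O(|\eta|)$. For small $\eta$ it is therefore still a contraction of the same ball. Its fixed point, the control, and the right-hand side of \eqref{moment} change by $O(|\eta|)$, uniformly in $\theta$ and in the data. So the map \eqref{brouwer} still sends $\B$ into itself. When $M=\{0\}$, this last step is not needed.

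For $\rho$ close to $1$, we thus obtain local controllability on $(0,\rho L)$ in time $\rho^3T/3\le T/2$, with controls of norm at most $\eps/2$ and a uniform radius. To use the exact time $T$, we steer $y_0$ to $0$, remain at $0$, and then steer $0$ to $y_T$.
\end{proof}

\begin{remark}
Our controls are small in $L^2$, but we obtain no smallness in $H^s$ for $s>0$. We expect the obstructions of \cite{CKN24,NX25} to persist for the Gardner equation when the controls are small in a sufficiently regular space. We do not determine the threshold.
\end{remark}

\end{document}
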